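# Weighted matching in general graphs in $\tilde O(n^2\log W)$ time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized combinatorial algorithm that computes an exact maximum-weight matching, or minimum-weight perfect matching, of a general graph in $O(n^2\,\mathrm{polylog}(n)\log(nW))$ time. Here $W$ bounds the absolute values of the integer weights. On dense graphs with polynomially bounded weights this is nearly linear in the input size. The previous bound there, $\tilde O(n^{2.5})$, dates to Gabow and Tarjan (1991). The algorithm uses no interior-point method, matrix multiplication or expander decomposition.

## 1. Introduction

Chuzhoy and Khanna [CK24a] asked whether combinatorial algorithms can compete with continuous methods for matching. They obtained $\tilde O(m^{1/3}n^{5/3})$ time for unweighted bipartite graphs. We obtain near-quadratic time for Edmonds' full problem, with weights and without bipartiteness.

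**Theorem 1.** Let $G$ be a simple graph with $n$ vertices and integer edge weights of absolute value at most $W\ge1$. A Las Vegas algorithm computes a maximum-weight matching of $G$, and a minimum-weight perfect matching if one exists, in time
$$O(n^2\,\mathrm{polylog}(n)\,\log(nW))$$
with high probability.

The model is the word RAM with $\Theta(\log(nW))$-bit words.

### Previous results

| Problem | Time | Source |
|---|---|---|
| **General, weighted** | $O(mn+n^2\log n)$ | Gabow [Gab18] |
| | $\tilde O(m\sqrt n\log(nW))$ | Gabow–Tarjan [GT91] |
| | $O(m\sqrt n\log(nW))$ | Duan–Pettie–Su [DPS18] |
| | $\tilde O(Wn^\omega)$ | Cygan–Gabow–Sankowski [CGS15] |
| | $\tilde O(n^2\log(nW))$ | **this paper** |
| General, unweighted | $n^{2+o(1)}$ | Li–Li–Zhang [LLZ26] |
| | $m^{1+o(1)}$ | OpenAI, as reported in [LLZ26] |
| Bipartite, polynomial weights | $\tilde O(m+n^{1.5})$ and $m^{1+o(1)}$, interior-point | [BLN+20, CKL+22] |
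| | $n^{2+o(1)}$, combinatorial | [HJS26] |
| Bipartite, unweighted | $n^{2+o(1)}$, then $\tilde O(n^2)$, combinatorial | [CK24b, BBL+25] |

The recent unweighted algorithms do not settle the weighted problem, because the known exact reduction loses a factor $W$ [Pet12].

To my knowledge, Theorem 1 is the first polynomial improvement on [GT91] for general polynomially bounded weights, by any method. It is faster whenever $m\ge n^{3/2+\epsilon}$. It gives no improvement when $m\le n^{3/2}$. On dense graphs it also replaces the $n^{o(1)}$ factor in the unweighted bounds by a polylogarithm.

### Outline and credit

The proof has three ingredients.

1. **Recovering blossoms (§3).** Any laminar optimal dual can be converted, in near-linear time, into the blossom structure that Edmonds' algorithm needs. This allows us to average dual solutions.
2. **A sparsification game (§4–5).** We run $\tilde O(k)$ Edmonds searches on subgraphs with $\tilde O(n^2/k)$ edges. Either they find $k$ augmentations, or their duals average to an improved dual that is feasible on the whole graph.
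3. **A scaling step (§6).** A recursion of depth $\log n$ halves the duality gap, however deeply the blossoms are nested.

Discarding large blossoms appears in [DPS18], and with essentially our size threshold in [LLZ26]. Doubling the sampling weight of violated constraints is due to Clarkson [Cla95]. Reweighting edges across directed cuts is used in [Li26, LLZ26]. One counting argument follows Clarkson and Shor [CS89]. Apart from standard tree techniques, the only black boxes are Edmonds' search and dynamic connectivity.

**Conventions.** Throughout, $n$ is the number of vertices of the original input, and subproblems have $\nu=O(n)$ vertices. The notation $\tilde O$ hides powers of $\log n$. "With high probability" (w.h.p.) means with probability $1-n^{-C}$ for any prescribed constant $C$. Bit lengths are discussed in §7.

## 2. Duals and Edmonds' search

Let $G=(V,E)$ have edge costs $c$. A *dual* $z$ assigns a number $z_S$ to each odd set $S\subseteq V$, with $z_S\ge0$ unless $S$ is a singleton. Its *loads*, *heights* and *value* are
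$$z(e)=\sum_{S:\,e\in\delta(S)}z_S,\qquad Y_z(v)=\sum_{S\ni v}z_S,\qquad \operatorname{val}(z)=\sum_Sz_S .$$
The dual is *feasible* if $z(e)\le c_e$ for all $e$, and *laminar* if its support is laminar. The *slack* of $e$ is $c_e-z(e)$.

To *drop* a non-singleton set is to set its value to zero. Dropping sets and lowering singleton values preserve feasibility and do not increase heights.

Let $U(M)$ be the set of free vertices of a matching $M$. For odd $S$, the number
$$\kappa_M(S)=|M\cap\delta(S)|+|U(M)\cap S|$$
is odd, and it equals 1 for singletons. Exchanging sums gives
$$\operatorname{err}_c(M,z):=c(M)+Y_z(U(M))-\operatorname{val}(z)
=\sum_{e\in M}(c_e-z(e))+\sum_Sz_S(\kappa_M(S)-1).\tag{1}$$
For feasible $z$, every term on the right is nonnegative. In particular, every perfect matching costs at least $\operatorname{val}(z)$.

A pair $(M,z)$ with $z$ feasible is *clean* if $\kappa_M=1$ on the support of $z$. It is *tight* if its error is zero. We use three simple operations.

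**Cleaning.** Drop any collection of sets with $\kappa_M(S)\ge3$. By (1), the value falls by at most half the error. So the error grows by a factor of at most $3/2$.

**Deleting free vertices.** If $(M,z)$ is clean, no edge of $M$ leaves a support set that meets $U(M)$. Discarding these sets gives a clean pair on $G-U(M)$ with the same slacks on $M$.

**Splitting into blocks.** Let $M$ be perfect and let $(M,z)$ be clean and laminar. Replace every support set with more than $|V|/2$ vertices by its complement, adding values when sets coincide. The replaced sets form a chain, so the result is laminar. Loads, value and cleanness are unchanged. We call this the *balanced form* of $z$.

Its maximal sets, together with the uncovered vertices, partition $V$ into *blocks* of size at most $|V|/2$. Let $z^B$ be its restriction to subsets of a block $B$. Then $(M[B],z^B)$ is a clean pair on $G[B]$ with exactly one free vertex. The load of an edge between two blocks is the sum of the heights of its ends.

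### Edmonds pairs

An *Edmonds pair* is a tight pair with the usual blossom structure. That is, it comes with a laminar family of odd sets, called *blossoms*, which includes all non-singleton support sets. Each blossom $S$ has $\kappa_M(S)=1$ and has an odd cycle of zero-slack edges through its children. Every edge of $M$ between children of $S$ lies on that cycle.

A vertex of degree one lies in no blossom. For any vertex $v$ of a blossom $S$, the cycle edges of $S$ and its descendants contain a perfect matching of $S-v$ of the above form.

**Fact 2 (Edmonds' search [Edm65, GMG86, Gab18]).** Given an Edmonds pair $(M,z)$ and a limit $D\ge0$, one can compute in $\tilde O(|V|+|E|)$ time a *duration* $s\in[0,D]$ and an Edmonds pair $(M,z')$ such that:

- $\sum_{S\ni v}|z'_S-z_S|\le s$ for every vertex $v$.
- $Y_{z'}(u)=Y_z(u)+s$ for every $u\in U(M)$.
- Either $s=D$, or we also obtain an Edmonds pair $(M^+,z')$ with $U(M^+)=U(M)\setminus\{x,y\}$ for two free vertices $x,y$.

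This is one phase of the weighted blossom algorithm, grown from all free vertices and stopped after total dual adjustment $D$. Up to sign, the customary variables are $Y_z(v)$ and $2z_S$. By tightness,
$$\operatorname{val}(z')=\operatorname{val}(z)+s|U(M)|,\qquad c(M^+)=c(M)+Y_{z'}(x)+Y_{z'}(y).\tag{2}$$

## 3. Recovering blossoms

**Lemma 3.** Let $(M,z)$ and $(M,\bar z)$ be tight, with $z$ laminar. Given $M$, $z$ and the heights $\bar Y$ of $\bar z$, one can compute in $\tilde O(|V|+|E|)$ time an Edmonds pair $(M',z')$ with
$$U(M')=U(M),\qquad c(M')=c(M),\qquad Y_{z'}\le\bar Y,$$
and with $Y_{z'}=\bar Y$ on $U(M)$. In particular, $\operatorname{val}(z')=\operatorname{val}(\bar z)$.

**Proof.** We use induction on $|V|$. A single vertex is trivial. Let $U=U(M)$.

*Step 1: an Edmonds pair on $G-U$.* Delete the free vertices from $(M,z)$ and split into blocks. For each block $B$, apply the lemma recursively to $G[B]$ and $M[B]$, with $z^B$ in the roles of both duals. Take the union of the results and add the edges of $M$ between blocks.

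Compared with the balanced form, no height has increased, and the heights at the ends of the added edges are unchanged. So all edges between blocks are feasible, and the added ones have zero slack. This gives an Edmonds pair on $G-U$ with a perfect matching $M'$. Both $M$ and $M'$ are optimal on $G-U$, so $c(M')=c(M)$.

*Step 2: the heights.* Restore $U$. Attach to each $v\notin U$ a new pendant vertex by an edge of cost $\bar Y(v)$. Extend $\bar z$ by zero on the pendants. Then $(M,\bar z)$ is still tight.

Give each free vertex $u$, including the pendants, the singleton value $\bar Y(u)-\lambda$, with $\lambda$ large enough for feasibility. Run Edmonds' search with limit $\lambda$. If it stopped early, (2) would give
$$c(M^+)<c(M)+\bar Y(x)+\bar Y(y).$$
This says that $\operatorname{err}_c(M^+,\bar z)<0$, which is impossible.

So every free vertex $u$ reaches height $\bar Y(u)$. The pendants have height zero, so feasibility of their edges gives $Y_{z'}(v)\le\bar Y(v)$ for $v\notin U$. Delete the pendants.

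The recursion has depth $O(\log n)$, and the subproblems at each depth are disjoint. ∎

## 4. A sparsification game

Let $F$ be a simple bipartite graph with at most $N$ vertices, where $N\le n^{O(1)}$ is a power of two. We write edges as $ab$ with $a$ on the left. Each edge has a length $\ell_{ab}\ge0$. A vector $p$ *violates* $ab$ if $p_a+p_b>\ell_{ab}$.

Fix an integer $1\le\tau\le N$. Round $t$ of the game has three moves.

1. We present a set $H_t\subseteq E(F)$.
2. An adaptive adversary returns $p^t\in[-N,N]^{V(F)}$. Each vertex must be incident to at most $\tau$ edges of $H_t$ violated by $p^t$.
3. We choose a step $\eta_t>0$.

**Theorem 4.** There is a randomized strategy that stops after $R=\tilde O(N/\tau)$ rounds with $\sum_t\eta_t=1/8$, and w.h.p. has the following properties.

**(a)** Every $H_t$ has $\tilde O(N\tau)$ edges, and the total time is $\tilde O(N^2)$.

**(b)** For every edge $e=ab$ there is $t_e\in\{0,\dots,R\}$ such that $e\in H_t$ for all $t>t_e$, and
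$$\sum_{t\le t_e}\eta_t(p^t_a+p^t_b)\le \ell_e/2+1/N .$$

We use the following concentration bound. Let $I_1,I_2,\dots$ be indicators, and let $\mu_j$ be the probability that $I_j=1$ given the past. With probability at least $1-2e^{-\rho}$, every prefix satisfies
$$\sum\mu_j\le2\sum I_j+2\rho\qquad\text{and}\qquad\sum I_j\le2\sum\mu_j+\rho.\tag{3}$$
This is the maximal inequality for the supermartingales $\exp\sum(\mu_j/2-I_j)$ and $\exp\sum(I_j-2\mu_j)$.

### 4.1 The strategy

Let $L=\Theta(\log n)$ be a power of two, with a sufficiently large constant and $L\ge64\log_2N$. The *scales* are $\theta\in\{1/N,2/N,4/N,\dots,N\}$.

Each scale has its own set of *live* edges, initially those with $\ell_e\le\theta$. Each of these edges has a *rank* and a *hit count*, both initially zero.

At the start, and after each round, apply the following rules in order at every scale.

1. Each edge that has just attained rank $i$, including rank 0 at the start, is *pinned* independently with probability
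$$q_i=\min\{1,\;72\cdot2^iL^2\tau/N\}.$$
2. Each live edge with $3L$ hits *expires*.
3. While some vertex has between 1 and $2\tau-1$ live edges, pin those edges.

A pinned or expired edge permanently stops being live at that scale. Ranks never exceed $\log_2N$, since $q_{\log_2N}=1$.

The set $H_t$ contains all edges pinned so far at any scale. It also contains, for each scale, $2\tau$ live edges at each vertex that has a live edge.

Given the reply $p=p^t$, define at scale $\theta$
$$\sigma=\theta/L,\qquad \pi_a=p_a-\theta\ \ (a\text{ left}),\qquad\pi_b=-p_b\ \ (b\text{ right}).$$
An edge $ab$ of length at most $\theta$ with $\pi_a>\pi_b$ is violated.

Let $h$ be the maximum of $(\pi_a-\pi_b)/\sigma$ over all scales and all left–right pairs $a,b$ in a common component of that scale's live graph. Put $h=0$ if there is no such pair.

If $h>0$, let $\eta_t$ be the power of two in $[1/h,2/h)$. If $h\le0$, or if that step would bring the total to at least $1/8$, choose $\eta_t$ instead to make the total exactly $1/8$. That round is the last.

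At each scale, draw a fresh uniform $\xi\in[0,1)$ and label every vertex by
$$g_t(v)=\lfloor\eta_t\pi_v/\sigma+\xi\rfloor.$$
A live edge $ab$ is *hit* if its labels differ. This is an *up-hit* if $g_t(a)>g_t(b)$ and a *down-hit* otherwise. Every hit increments the hit count. An up-hit also increments the rank.

### 4.2 The number of rounds

Call a round *critical* for a scale if some left–right pair $a,b$ in one live component has $g_t(a)>g_t(b)$. By the choice of $\eta_t$, every round but the last is critical for some scale.

Fix a scale. Every critical round hits an edge, so there are at most $3LN^2$ of them. We now improve this bound.

In a critical round, at least $\tau$ live edges $ab'\in H_t$ are not violated. Their other ends have $g_t(b')\ge g_t(a)$. Similarly, $b$ has at least $\tau$ live neighbours with labels at most $g_t(b)$. Record these two sets of neighbours.

Also, for each vertex $v$ that has a live edge in round 1, record its live neighbours in the last round in which it has any.

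We have recorded $n^{O(1)}$ sets, each of size at least $\tau$. So some set $P$ of $O((N/\tau)\log n)$ vertices meets them all. This set is used only in the analysis.

Choose $f(v)\in P$ in the last neighbourhood of $v$. Since the live graph only shrinks, the edge $vf(v)$ is live whenever $v$ has any live edge.

Form a multigraph on $P$ as follows. For each edge $uv$ live in round 1, add a *link* $f(u)f(v)$ whose weight is the last round in which $uv$ is live. Take a maximum-weight spanning forest. Let $Q$ consist of

- the three edges $f(u)u$, $uv$, $vf(v)$ for each forest link, and
- the edge $xf(x)$ for each $x\in P$ for which $f(x)$ is defined.

Then $|Q|\le4|P|$.

Suppose distinct $x,y\in P$ are joined by a live path in round $t$. Then $f(x)$ and $f(y)$ are joined by links of weight at least $t$, and hence by forest links of weight at least $t$. So $x$ and $y$ are joined by live edges of $Q$.

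In a critical round, two vertices of $P$ in one live component have different labels. Hence an edge of $Q$ is hit. There are therefore at most $3L|Q|=\tilde O(N/\tau)$ critical rounds per scale. This bound is deterministic.

### 4.3 The size of $H_t$

Fix a scale. Rule 3 is applied at most once per vertex, so it pins at most $2\tau N$ edges. For Rule 1 we show the following.

**Claim.** W.h.p., for every $i$, at most $N^2/2^i$ edges ever attain rank $i$.

**Proof.** This is trivial for rank 0. We fix $i$ and bound the number of edges attaining rank $i+1$. We may assume $q_i<1$.

A round *separates* two vertices if it gives them different labels. For a set $J$ of rounds, call an edge $ab$ *$J$-bad* if some round of $J$ separates its ends, the first such round $t$ has $g_t(a)>g_t(b)$, and $ab$ attained rank $i$ before round $t$. The edge need not be live in round $t$.

*Few $J$-bad edges are pinned on attaining rank $i$.* Refine the trivial partition of the vertices by the labels of the rounds in $J$, in order. When a class splits, mark the vertices outside one largest part. Each vertex is marked at most $\log_2N$ times.

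Consider a $J$-bad edge pinned on attaining rank $i$. In its first separating round $t\in J$, it belongs to $H_t$, is violated, and has an end that is marked in that round. So there are at most $\tau N\log_2N\le LN\tau$ such edges.

*Hence there are few $J$-bad edges.* The *pattern* of $J$ specifies, for each pair of vertices, its first separating round in $J$ and the order of its two labels in that round.

To encode a pattern, sort the vertices lexicographically by their label sequences on $J$, and list the first separating round of each consecutive pair. By §4.2, there are only $e^{O(N\log n)}$ possible patterns.

For a fixed pattern, whether an edge is bad is determined when it attains rank $i$, before its coin is tossed. Apply (3) with $\rho=LN$ to the coins of the bad edges, and take a union bound over patterns. W.h.p., simultaneously for all $J$,
$$\#\{J\text{-bad edges}\}\le\frac{2LN\tau+2LN}{q_i}\le\frac{N^2}{18L\,2^i}.\tag{4}$$

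*A suitable $J$.* Fix an execution satisfying (4). Put each round into $J$ independently with probability $1/(3L)$.

Suppose an edge attains rank $i+1$ in round $t$. It was live until then, so fewer than $3L$ earlier rounds separate its ends. It is therefore $J$-bad with probability at least
$$\frac1{3L}\Bigl(1-\frac1{3L}\Bigr)^{3L-1}\ge\frac1{9L}.$$
Taking expectations in (4), at most $N^2/2^{i+1}$ edges attain rank $i+1$. ∎

By the claim, the pinning probabilities at each rank sum to at most $72L^2N\tau$. By (3), Rule 1 pins $\tilde O(N\tau)$ edges w.h.p. Thus $|H_t|=\tilde O(N\tau)$.

### 4.4 Running time

At each scale, maintain a spanning forest of the live graph with the deterministic dynamic connectivity structure of [HLT01]. It takes $O(\log^2N)$ amortized time per update. Forming $H_t$ and computing $h$ and the labels takes $\tilde O(N\tau)$ time per round.

To find the hits, queue all forest edges whose ends have different labels. Delete them one at a time, and queue any replacement edge whose ends have different labels. When the queue is empty, the labels are constant on components. So exactly the hit edges have been deleted. Reinsert those that remain live.

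Each edge is hit at most $3L$ times per scale. The total time is thus $\tilde O(N^2+RN\tau)=\tilde O(N^2)$. This proves (a).

### 4.5 Proof of (b)

Fix an edge $e=ab$ and a scale $\theta\ge\ell_e$. Consider the numbers
$$x_t=\eta_t(p^t_a+p^t_b-\theta)=\eta_t(\pi_a-\pi_b)$$
over the rounds in which $e$ is live at this scale. Let $X^+_\theta$ and $X^-_\theta$ be the sums of their positive and negative parts.

The choice of $\eta_t$ ensures $x_t\le2\sigma$. Given everything before $\xi$ is drawn, an up-hit therefore has probability at least $x_t^+/(2\sigma)$. A down-hit has probability at most $x_t^-/\sigma$.

There are at most $\log_2N\le L/64$ up-hits. If $e$ expires, it has at least $3L-L/64$ down-hits. So (3) with $\rho=L/64$ gives, w.h.p. for all edges and scales,
$$X^+_\theta\le\theta/8,\qquad\text{and}\qquad X^-_\theta\ge\theta\ \text{ if $e$ expires at scale }\theta.\tag{5}$$

Let $t_e$ be the round after which $e$ is first pinned at any scale. Put $t_e=0$ if it is pinned at the start, and $t_e=R$ if it is never pinned. Let $X$ be the sum in (b).

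If $t_e=0$, there is nothing to prove. If $\ell_e>N$, then $X\le2N/8\le\ell_e/2$.

Otherwise, $e$ does not expire at scale $N$, since $X^-_N\le3N/8$. Let $\theta$ be the smallest scale at which $e$ is live in round $t_e$. By (5), any subset of the rounds $1,\dots,t_e$ contributes at most $\theta/8+\theta/8=\theta/4$ to $X$. There are two cases.

- If $\theta$ is the smallest scale that is at least $\ell_e$, then $X\le\theta/4\le\ell_e/2+1/N$.
- Otherwise, $e$ expired at scale $\theta'=\theta/2$ in some round $t'<t_e$. By (5), the rounds up to $t'$ contribute at most $\theta'/8-\theta'+\theta'/8=-3\theta/8$. The later rounds contribute at most $\theta/4$. So $X<0$.

This completes the proof of Theorem 4. ∎

## 5. One stage

A *stage* either makes $k$ augmentations or raises the free vertices. It may lower the costs slightly to do so.

**Lemma 5.** Let $(M,z)$ be an Edmonds pair for $c$ on a $\nu$-vertex graph, with heights $Y$ and free set $U$. Let $D>0$, and let $1\le k\le\nu$ be an integer.

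In $\tilde O(\nu^2)$ time, w.h.p., one can compute costs $c'\le c$ with $\|c-c'\|_1\le3kD$, an Edmonds pair $(M',z')$ for $c'$, and a duration $s$. Write $Y'$ and $U'$ for the new heights and free set. The stage is of one of two types:

- *Augmenting:* $s=0$, $U'\subseteq U$ and $|U'|=|U|-2k$.
- *Rising:* $s=D/8$ and $U'=U$.

In both cases,

1. $c'(M')\le c(M)+Y(U\setminus U')$;
2. $Y'\le Y+s$;
3. $\operatorname{val}(z')\ge\operatorname{val}(z)+s|U'|-3kD$;
4. $Y'(U')\ge Y(U')+s|U'|-3kD$.

**Proof.** Item 4 follows from items 1 and 3, because both pairs are tight. Let $\Omega$ be the blossom family of $(M,z)$, and put $\tau=\lceil\nu/k\rceil$. Call an odd set *new* if it is neither a singleton nor in $\Omega$.

**The auxiliary graph.** Form the inclusion tree of the singletons and $\Omega$, with an extra root. Identify each set with the tree edge above it. Among these sets, an edge $uv$ of $G$ leaves exactly those on the tree path from $u$ to $v$.

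Take a centroid decomposition of the tree, and let $o(u,v)$ be the first centroid chosen on that path. For fixed $u$, it takes only $O(\log n)$ values.

Orient the edges of $G$ arbitrarily. Represent $e=uv$ by an edge from a left vertex $(u,o)$ to a right vertex $(v,o)$, where $o=o(u,v)$. Give it length
$$\ell_e=(c_e-z(e))/D.$$
This defines a simple bipartite graph $F$, whose edges we identify with those of $G$. Choose a power of two $N\ge\max\{2\nu,|V(F)|\}$ with $N=\tilde O(\nu)$. We play the game on $F$.

**The working state.** After $i$ augmentations we hold a matching $M_i$ and a family $\Omega_i\subseteq\Omega$ closed under taking sub-blossoms. Let $z^i$ be $z$ with $\Omega\setminus\Omega_i$ dropped. Put $c^i_e=z^i(e)$ for $e\in M_i$, and $c^i_e=c_e$ otherwise.

Then $z^i$ is feasible for $c^i\le c$. The cycle edges of $\Omega_i$ keep their original loads, so they have zero slack. We maintain that $(M_i,z^i)$ is an Edmonds pair for $c^i$ with these cycles, and that
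$$\operatorname{val}(z^i)\ge\operatorname{val}(z)-iD,\qquad\|c-c^i\|_1\le3iD.\tag{6}$$
Initially $M_0=M$ and $\Omega_0=\Omega$.

Repeatedly run Edmonds' search from $(M_i,z^i)$, with costs $c^i$ and limit $D$. Use only the edges of the current set $H_t$, of $M_i$, and of the blossom cycles. There are two cases.

**Case 1: the search augments to $M^+$.** Discard the search's dual. By (2), $\operatorname{err}_{c^i}(M^+,z^i)\le2D$.

While some maximal remaining blossom has $\kappa_{M^+}\ge3$, drop it. This defines $\Omega_{i+1}$. As in cleaning, the value falls by at most $D$, and the error becomes at most $3D$.

In each remaining maximal blossom $S$, the matching $M^+$ perfectly matches $S-v$ for some $v$. Replace this part by the matching formed from cycle edges, and call the result $M_{i+1}$. By (1), the error does not increase.

Now $\kappa_{M_{i+1}}=1$ on all of $\Omega_{i+1}$. Hence
$$\|c-c^{i+1}\|_1=\operatorname{err}_c(M_{i+1},z^{i+1})\le3D+\|c-c^i\|_1,$$
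and the invariant is maintained.

If $i+1<k$, search again with the same $H_t$. If $i+1=k$, return $c^k$ and $(M_k,z^k)$ as an augmenting stage. Items 2 and 3 are immediate. Each dropped set contains at most one vertex of $U$, so
$$c^k(M_k)=\operatorname{val}(z^k)-Y_{z^k}(U')\le\operatorname{val}(z)-Y(U')=c(M)+Y(U\setminus U').$$
This is item 1.

**Case 2: the search reaches its limit.** Take its dual and drop all new sets with more than $\tau$ vertices. Call the result $w^t$.

Summing the first property in Fact 2 over all vertices shows that the dropped values total at most $\nu D/\tau\le kD$. By (2), (6) and $|U(M_i)|\ge|U|-2k$,
$$w^t(e)\le c_e\ \ (e\in H_t),\qquad Y_{w^t}\le Y+D,\qquad\operatorname{val}(w^t)\ge\operatorname{val}(z)+D|U|-4kD.\tag{7}$$

Put $d^t=w^t-z$. Leave the working state unchanged, and answer the game with
$$p^t_{(u,o)}=\frac1D\Bigl(\sum_{S\text{ on the tree path from }u\text{ to }o}d^t_S+\sum_{\text{new }S\ni u}d^t_S\Bigr).$$
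We have $|p^t_{(u,o)}|\le\sum_S|d^t_S|/D\le k+\nu\le N$.

Since $d^t_S\ge0$ for new sets, every edge $uv$ satisfies
$$d^t(uv)\le D\bigl(p^t_{(u,o)}+p^t_{(v,o)}\bigr).\tag{8}$$
Equality holds unless some new support set of $w^t$ contains both $u$ and $v$. These sets are laminar and have size at most $\tau$. So each $u$ has at most $\tau$ such partners $v$.

For $e\in H_t$, (7) gives $d^t(e)\le D\ell_e$. Hence $p^t$ is a legal reply.

**When the game ends.** By Theorem 4(b), (7) and (8), every edge of $G$ satisfies
$$\sum_t\eta_td^t(e)\le D(\ell_e/2+1/N)+D\ell_e/8\le c_e-z(e)+D/N.$$
Form $\frac78z+\sum_t\eta_tw^t$ and lower every singleton by $D/N$. The result $\bar z$ is a feasible dual on all of $G$. By (7),
$$Y_{\bar z}\le Y+D/8,\qquad\operatorname{val}(\bar z)\ge\operatorname{val}(z)+D|U|/8-2kD .$$
Thus the original matching $M$ has $\operatorname{err}_c(M,\bar z)\le2kD$.

Clean $\bar z$ completely with respect to $M$. Its value falls by at most $kD$, and its error becomes at most $3kD$. Put $c'_e=\bar z(e)$ for $e\in M$, and $c'_e=c_e$ otherwise. Then $\|c-c'\|_1\le3kD$, and $(M,\bar z)$ is tight for $c'$.

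In the original dual $z$, lower one end of each $e\in M$ by $c_e-c'_e$. This gives a laminar dual that is also tight with $M$ for $c'$. Apply Lemma 3 to these two duals. Its output satisfies items 1–3, and we return it as a rising stage.

**Time.** There are $k+\tilde O(N/\tau)=\tilde O(k)$ searches, each on $\tilde O(\nu^2/k)$ edges. We store $\bar z$ as a weighted list of $\tilde O(k)$ laminar duals. For each of them, the numbers $\kappa_M(S)$, the heights and the loads on $M$ take $\tilde O(\nu)$ time, using lowest common ancestors. The total is $\tilde O(\nu^2)$. ∎

## 6. Reducing the error

Let $K=\Theta(\log^2n)$ be a power of two, with a sufficiently large constant. Each algorithm in this section runs w.h.p. in $\tilde O(\nu^2)$ time on a $\nu$-vertex graph. In Lemmas 6 and 7, $\Gamma>0$ is only an upper bound, so we may round it up to a power of two.

**Lemma 6 (completing a matching).** Let $(M,z)$ be an Edmonds pair for $c$. Suppose some perfect matching costs at most $\operatorname{val}(z)+\Gamma$. Then one can compute $c'\le c$ with $\|c-c'\|_1=O(\Gamma\log n/K)$, and an Edmonds pair for $c'$ whose matching is perfect.

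**Proof.** While $|U|\ge K$, let $j$ be the largest power of two at most $|U|$. Run a stage with $k=j/K$ and $D=\Gamma/(Kj)$. Thus $kD=\Gamma/K^2$.

An augmenting stage removes at least a $1/K$ fraction of the free vertices. So there are $O(K\log n)$ such stages, and together they reduce the dual value by $O(\Gamma)$.

A rising stage increases the value by at least $\Gamma/(8K)-3\Gamma/K^2\ge\Gamma/(16K)$. Every dual is feasible for the initial costs, so the value never exceeds its initial value plus $\Gamma$. Hence there are $O(K)$ rising stages.

The total cost decrease is $O(K\log n)\cdot3\Gamma/K^2$. Finish with fewer than $K$ ordinary searches on the whole graph, each run until it augments. ∎

To combine solutions on different blocks, we need the edges between blocks to stay feasible. The next lemma ensures this by bringing the heights in a block below prescribed caps. It may leave additional vertices free.

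**Lemma 7 (imposing caps).** Let $\bar z$ be feasible for costs $\bar c$ on $G$, with heights $\bar Y$. Let $c\le\bar c$ satisfy $\|\bar c-c\|_1\le\Gamma$. Suppose that for some vertex $b$ we have an Edmonds pair for $c$ on $G-b$, whose matching $M$ is perfect and satisfies
$$c(M)+\bar Y(b)\le\operatorname{val}(\bar z)+\Gamma.$$
Then one can compute $c'\le c$ with $\|c-c'\|_1=O(\Gamma\log n/K)$, and a tight laminar pair $(M',z')$ for $c'$ on $G$, such that
$$Y_{z'}\le\bar Y,\qquad\operatorname{val}(z')\ge\operatorname{val}(\bar z)-O(\Gamma).$$

**Proof.** Attach two pendant vertices to every vertex $v$ of $G$, by edges of cost $\bar Y(v)$ in both $c$ and $\bar c$. Extend $\bar z$ by zero on the pendants. It remains feasible for $\bar c$.

Call $b$ and the pendants *roots*. Add them to the Edmonds pair as free vertices, giving root $u$ height $\bar Y(u)-\lambda$. Here $\lambda\ge\lambda_0:=\Gamma/K$ is large enough for feasibility.

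We will run searches and stages, subtracting each duration from $\lambda$. Below, $c,M,U,Y$ denote the current state, and $\Lambda$ is the sum of $3kD$ over the stages so far. Fact 2 and items 2 and 4 of Lemma 5 maintain
$$Y(u)\le\bar Y(u)-\lambda\ \text{ for every root }u,\qquad\sum_{u\in U}\bigl(\bar Y(u)-\lambda-Y(u)\bigr)\le\Lambda.\tag{9}$$

Consider $\Phi=c(M)+\bar Y(U)$. Initially $\Phi\le\operatorname{val}(\bar z)+\Gamma$. Applying (1) to $\bar c$ and $\bar z$ shows that at all times
$$\Phi\ge\operatorname{val}(\bar z)-\Gamma-\Lambda.\tag{10}$$
By (2), item 1 of Lemma 5 and (9), $\Phi$ never increases. Each root that becomes matched decreases it by at least the current $\lambda$.

*First part.* Run ordinary searches on the whole graph, with limit $\lambda-\lambda_0$, until $\lambda=\lambda_0$. By (10), there are at most $K$ augmentations.

*Second part.* While $\lambda>\lambda_0/\nu$, let $\hat\lambda$ be the largest power of two at most $\lambda$. Run a stage with $k=\lambda_0/\hat\lambda$ and $D=\hat\lambda/K$. Here $k\le2\nu$, the extended graph has $3\nu$ vertices, and $kD=\Gamma/K^2$.

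Each rising stage multiplies $\lambda$ by at most $1-1/(16K)$, so there are $O(K\log n)$ of them. Each augmenting stage decreases $\Phi$ by at least $2\Gamma/K$. If there are $\alpha$ augmenting stages, (10) gives
$$2\alpha\Gamma/K\le2\Gamma+3\bigl(\alpha+O(K\log n)\bigr)\Gamma/K^2.$$
So $\alpha=O(K)$ and $\Lambda=O(\Gamma\log n/K)$.

*Removing the pendants.* Delete the pendants, and let $M'$ be the remaining matching. Pendants lie in no blossom, so the remaining pair is tight and laminar. Each $v\in U(M')$ is of one of two kinds.

- It was matched to a pendant $r$. Then $Y(v)=c_{vr}-Y(r)\ge c_{vr}$ by (9).
- It is $b$, and $b$ was still free. Then $Y(b)\ge\bar Y(b)-\lambda-\Lambda$ by (9).

The remaining dual therefore has value
$$c(M')+Y(U(M'))\ge\Phi-\lambda-\Lambda\ge\operatorname{val}(\bar z)-O(\Gamma).$$

Every vertex $v$ had a free pendant $r_v$. Feasibility gives $Y(v)-\bar Y(v)\le-Y(r_v)$. By (9), the excesses $(Y(v)-\bar Y(v))^+$ sum to at most $\nu\lambda+\Lambda\le\lambda_0+\Lambda$.

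Subtract each vertex's excess from its singleton value, and from the cost of its edge in $M'$ if it has one. This preserves tightness and gives all the claims. ∎

**Lemma 8.** Let $M$ be perfect, and let $(M,z)$ be clean and laminar with error $\Gamma$, on a graph with $\nu\le n$ vertices. One can compute $c'\le c$ with
$$\|c-c'\|_1\le\frac{\log_2\nu}{4\log_2n}\,\Gamma,$$
and an Edmonds pair for $c'$ whose matching is perfect.

**Proof.** If $\Gamma=0$, apply Lemma 3 with $\bar z=z$. Otherwise split into blocks. Let $\Gamma_B$ be the total slack of $M[B]$, so that $\sum_B\Gamma_B\le\Gamma$.

If $\Gamma_B=0$, which includes singleton blocks, keep the tight pair $(M[B],z^B)$.

If $\Gamma_B>0$, delete the free vertex $b$ from $(M[B],z^B)$. This gives a clean laminar pair with error $\Gamma_B$ on $G[B]-b$. Recurse on it.

The recursion lowers the costs by at most $\Gamma_B$ in total. It returns a perfect matching of $G[B]-b$ that is optimal for the lowered costs. Its cost is therefore at most
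$$c(M[B])=\operatorname{val}(z^B)+\Gamma_B-Y_{z^B}(b).$$
So Lemma 7 applies to $G[B]$, with $\bar z=z^B$ and bound $\Gamma_B$.

Take the union of the resulting pairs, leaving all edges between blocks unmatched. No height exceeds its value in the balanced form, so these edges are feasible. The union is thus a tight laminar pair for the lowered costs. Its value is at least
$$\operatorname{val}(z)-O(\Gamma)=c(M)-O(\Gamma).$$
Convert it to an Edmonds pair by Lemma 3, and apply Lemma 6 with bound $O(\Gamma)$.

Outside the recursive calls, the costs fall by $O(\Gamma\log n/K)$. By the choice of $K$, this is at most $\Gamma/(4\log_2n)$. Blocks have at most $\nu/2$ vertices, so the stated bound follows by induction. The recursion has logarithmic depth and disjoint subproblems, so the time is $\tilde O(\nu^2)$. ∎

## 7. Proof of Theorem 1

Both problems reduce to minimum-cost perfect matching in a complete graph with an even number of vertices.

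- For minimum-weight perfect matching, give missing edges cost $nW+1$.
- For maximum-weight matching, add a vertex if $n$ is odd. Give each edge $e$ cost $-\max\{w_e,0\}$, and give missing edges cost zero.

All costs have absolute value at most $W'=nW+1$. We may assume $n\ge4$.

Start with any perfect matching and with all singleton values equal to $-W'$. This dual is feasible and laminar, and the error is at most $\Gamma=2nW'$. While $\Gamma\ge1$, perform the following iteration.

1. Clean the dual completely. The error is now at most $3\Gamma/2$.
2. Apply Lemma 8, keep the new pair $(M,z)$, and restore the true costs $c$. The dual is feasible for $c$, and
$$\operatorname{err}_c(M,z)=c(M)-c'(M)\le3\Gamma/8.$$
3. Round every $z_S$ down to a multiple of the largest power of two not exceeding $1/(16n)$. There are at most $2n$ support sets, so the error grows by at most $1/8$.
4. Replace $\Gamma$ by $\Gamma/2$. It still bounds the error.

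After $O(\log(nW))$ iterations, $c(M)-\operatorname{val}(z)<1$. Since the costs are integers, $M$ is optimal.

Each iteration succeeds w.h.p. in $\tilde O(n^2)$ time. Its output can be checked for feasibility and for the claimed error in $\tilde O(n^2)$ time. We repeat an iteration if it overruns its time bound or fails the check. This makes the algorithm Las Vegas.

**Bit lengths.** At the start of each iteration, the dual in balanced form has entries of magnitude $n^{O(1)}W$. To see this, note that every perfect matching has error $n^{O(1)}W$. In the complete graph, each edge lies in some perfect matching. Each non-singleton odd set of size at most $n/2$ is left by three edges of some perfect matching. So (1) bounds all slacks and all non-singleton values. This bounds all sums $z_{\{u\}}+z_{\{v\}}$, and hence all singleton values.

Within an iteration, all numbers are dyadic. Each is produced by a chain of $\mathrm{polylog}(n)$ searches, stages and applications of Lemma 3. A search adds at most one fractional bit, by the usual parity argument. The searches played in one game all start from that stage's input dual, with some sets dropped. The parameter $D$ is a power of two, and both $D$ and the steps $\eta_t$ have denominators $n^{O(1)}$.

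Each operation in the chain therefore adds only $\mathrm{polylog}(n)$ bits. All numbers have $O(\log W)+\mathrm{polylog}(n)$ bits, and only that many bits of each shift $\xi$ affect the labels. Arithmetic thus costs a polylogarithmic factor. ∎
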